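\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sp}{\partial\mathcal{B}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\poly}{\mathrm{poly}}

\title{Local Maxima in Smoothed Polynomial Time\\ by Power Iteration along a Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scale invariant power iteration (SCI-PI) converges linearly once it is near a nondegenerate local maximum. This leaves open how to get there and how slow the linear rate may be. In the worst case, computing a local maximum to high accuracy is CLS-hard. We prove that the task takes smoothed polynomial time. The algorithm runs SCI-PI while the data follow a short random walk that ends at the given instance. On a Gaussian perturbation of a smooth instance, it finds with high probability a strict local maximum with an inverse polynomial spectral gap, and it computes this point to accuracy $\varepsilon$ in a polynomial times $\log(1/\varepsilon)$ steps. Neither convexity nor a benign landscape is assumed. The one structural hypothesis is a transversality condition, which scale invariance supplies through Euler's identity. In particular, a real eigenvector of a random symmetric tensor of any order can be computed in polynomial time with high probability. The method extends to block, unconstrained and discrete problems. Under Gaussian perturbation of the weights, it finds a locally maximal cut of any graph, and a pure Nash equilibrium of any explicitly given congestion game, in expected polynomial time.
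\end{abstract}

\section{Introduction}

From a random starting point, power iteration computes the leading eigenvector of a matrix to accuracy $\varepsilon$ in a number of steps governed by the inverse spectral gap and by $\log(1/\varepsilon)$. The update $x\leftarrow\nabla f(x)/\|\nabla f(x)\|$ extends it to the problem
\begin{equation}\label{prob}
\text{maximize}\quad f(x)\quad\text{subject to}\quad x\in\Sp_d=\{x\in\R^d:\|x\|=1\}.
\end{equation}
Kim, Kim and Klabjan \cite{KKK} studied this update for scale invariant $f$ under the name SCI-PI. They proved that it converges linearly near a local maximum with a spectral gap, at a rate determined by the Hessian there.

Two things separate their theorem from a bound on the running time: one must reach such a neighborhood, and the gap must not be exponentially small. Global results give less. Approximate stationary points can be found in $\poly(1/\varepsilon)$ steps \cite{JNRS,Jin}, but they need not be close to any local maximum. Linear convergence holds for generic tensors \cite{HuLi}, but without a polynomial bound on the constants. Error bounds for related multiplicative methods \cite{ChuLi} use special structure. There is also a complexity barrier. If $q$ is a quadratic form, the local maxima of $q(x_1^2,\dots,x_d^2)$ on $\Sp_d$ give KKT points of $q$ on the simplex. Finding these to high accuracy is complete \cite{GH} for the class CLS of problems solvable by gradient descent \cite{FGHS}. So a bound of the form $\poly(d)\log(1/\varepsilon)$ is unlikely to hold for all instances.

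We therefore turn to smoothed analysis \cite{ST}, in which an adversary chooses the data and a small Gaussian is added. The obstacle is that there can be exponentially many local maxima, and some of them stay exponentially ill-conditioned under every small perturbation (Example~\ref{ex:bad}). Isolation arguments \cite{BV} control the global optimum, but not the one that a local method happens to find. Homotopy methods solve complex polynomial systems in average and smoothed polynomial time \cite{BP,BC,Lairez}, but real solutions can disappear along a path. The real algorithms of Montanari and Subag \cite{MS} treat random systems that are underdetermined or of very large degree. Smoothing does not always help either: two-player Nash equilibria remain hard \cite{CDT}.

The same obstacle is well known in discrete local search. The smoothed running time of the FLIP method for local Max-Cut is polynomial on complete graphs \cite{ABPW}, while the bounds we know for general graphs are quasi-polynomial \cite{ER,CGVYZ}. For congestion games, polynomial bounds have been proved under structural restrictions \cite{GGM} or for approximate equilibria \cite{Gia}.

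We get around the obstacle by letting the algorithm select a well-conditioned maximum. The data are moved along a random walk, and SCI-PI is run after every move. At a point that is not well-conditioned, a random move produces an unusually large expected increase of the objective. The objective is bounded, so this can happen only at a small fraction of the times. We let the walk end at the given instance after a random number of moves. The perturbation in the instance then makes the last time statistically almost indistinguishable from a typical one.

Several ingredients have precedents. Averaging a condition number along a path of random instances is the central idea of \cite{BP,BC}, and Lairez \cite{Lairez} uses the randomness of the input inside the algorithm. The principle that ascent either improves the objective or stays localized is taken from \cite{Jin}. Accepting only moves with a minimum gain is standard in approximate local search \cite{OPS}. Perturbing the data during local search is a known heuristic \cite{CH}. We know of no earlier polynomial bound of the generality proved here.

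The main results are these.
\begin{enumerate}
\item For every smooth family of problems \eqref{prob} that satisfies a transversality condition, SCI-PI along a random walk computes a strict local maximum in smoothed polynomial time, with logarithmic dependence on the accuracy (Theorem~\ref{thm:main}).
\item Scale invariance implies the condition for natural perturbations. This gives polynomial bounds for general smooth scale invariant problems, for $L_p$-norm PCA and for real tensor eigenvectors (Corollaries~\ref{cor:si} and~\ref{cor:tensor}).
\item The method extends to products of spheres and to unconstrained variables (Theorem~\ref{thm:block}). It also solves every local search problem with a linear objective in $0$--$1$ features with polynomially many neighborhood searches in expectation (Theorem~\ref{thm:discrete}).
\end{enumerate}

Section~\ref{sec:model} sets up the model, and Section~\ref{sec:alg} presents the algorithm and its analysis. Extensions follow in Section~\ref{sec:ext} and applications in Section~\ref{sec:app}. Three lemmas are proved in the appendix. Running times refer to real arithmetic with access to uniform and Gaussian samples.

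\section{Perturbed Scale Invariant Problems}\label{sec:model}

As in \cite{KKK}, a function $\phi$ is \emph{scale invariant} if $\phi(cx)=|c|^p\phi(x)$ for some $p>0$ (the multiplicative case) or $\phi(cx)=\phi(x)+q\ln|c|$ for some $q\neq0$ (the additive case). Differentiating in $c$ gives Euler's identity, which reads in the two cases
\begin{equation}\label{euler}
x^T\nabla\phi(x)=p\,\phi(x),\qquad x^T\nabla\phi(x)=q .
\end{equation}

We consider a known family of objectives $f(x,\theta)$ with $d\ge2$ and data $\theta\in\R^m$. The algorithm receives
\[
\theta\sim N(\bar\theta,\sigma^2I_m),\qquad 0<\sigma\le1,
\]
where $\bar\theta$ is arbitrary and unknown, and it must find a local maximum of $f(\cdot,\theta)$. Vectors and data carry the Euclidean (Frobenius) norm, and derivatives carry the operator norm. The symbol $\nabla$ without a subscript refers to $x$.

Let $\Pi(x)=x/\|x\|$ and $F(x,\theta)=f(\Pi(x),\theta)$. For $x\in\Sp_d$, let $P_x$ be the orthogonal projector onto the tangent space $T_x=x^\perp$, and put
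\[
\lambda=x^T\nabla f,\qquad g=\nabla F=P_x\nabla f,\qquad H=P_x\nabla^2F\,P_x=P_x(\nabla^2f-\lambda I)P_x .
\]
We regard $H$ as an operator on $T_x$. If $g=0$ and $H\prec0$, then $x$ is a strict local maximum. A starting point $x_0\in\Sp_d$, not depending on $\theta$, is fixed throughout.

\begin{definition}\label{def:reg}
For $\theta\in\R^m$ and $\kappa\in(0,1]$, let $D$ be the closed ball of radius $\kappa$ around $\theta$, let
\[
\Lv=\{(x,\theta')\in\Sp_d\times D:\ F(x,\theta')\ge F(x_0,\theta)-\kappa\},
\]
and let $U$ be the set of points within distance $1/2$ of some $x$ that occurs in $\Lv$. We call $\theta$ \emph{$\kappa$-regular} if the following hold.
\begin{enumerate}
\item[(a)] On $U\times D$, the function $F$ and its first two derivatives in $(x,\theta')$ have norm at most $1$, and the second derivative is $1$-Lipschitz along segments. Also $|\lambda|\le1$ on $(U\cap\Sp_d)\times D$.
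\item[(b)] For all $(x,\theta')\in\Lv$ and all unit vectors $v\in T_x$, we have $\|\nabla_\theta\big(v^Tg(x,\theta')\big)\|\ge\kappa$.
\end{enumerate}
\end{definition}

Condition (a) is arranged by dividing a smooth $f$ by a bound on its derivatives. Condition (b) is the transversality condition: the data can move the gradient in every tangent direction. It places no restriction on the number or the conditioning of the stationary points. The next proposition derives it from scale invariance.

\begin{proposition}\label{prop:euler}
Let $f(x,A)=\phi(Ax)$ with $A\in\R^{n\times d}$, where $\phi$ is scale invariant and twice differentiable near $Ax\ne0$. For $x\in\Sp_d$ and a unit vector $v\in T_x$,
\[
\|\nabla_A\big(v^Tg(x,A)\big)\|\ \ge\ \frac{|\lambda(x,A)|}{\|Ax\|},
\]
where $\lambda(x,A)=p\,f(x,A)$ in the multiplicative case and $\lambda(x,A)=q$ in the additive case.
\end{proposition}

\begin{proof}
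We have $v^Tg=\nabla\phi(Ax)^TAv$. For a unit vector $u$, moving $A$ in the unit direction $uv^T$ leaves $Ax$ unchanged. The derivative of $v^Tg$ in this direction is therefore $\nabla\phi(Ax)^Tu$. So the left side is at least $\|\nabla\phi(Ax)\|$. Now apply the Cauchy--Schwarz inequality to $\lambda=\nabla\phi(Ax)^TAx$ and use \eqref{euler}.
\end{proof}

A scale invariant objective can always be perturbed by a linear change of variables, which keeps it scale invariant. This perturbation is regular.

\begin{proposition}\label{prop:all}
Let $\phi$ be scale invariant on $\R^d$. Suppose that $\phi$ and its first three derivatives exist and are bounded by $L$ on $\{1/2\le\|u\|\le2\}$. In the multiplicative case assume $\phi(x_0)>0$ and put $\ell=\min\{1,p\}\,\phi(x_0)$. In the additive case put $\ell=|q|$. There is an absolute constant $C\ge1$ such that every $A$ with $\|A-I\|_{\rm op}\le\ell/(8L)$ is $\kappa$-regular for the family $\phi(Ax)/(CL)$, with $\kappa=\ell/(8CL)$.
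\end{proposition}

\begin{proof}
Since $\ell\le L$, every $A'\in D$ satisfies $\|A'-I\|_{\rm op}\le1/4$, so $1/2\le\|A'\Pi(x)\|\le2$. The first three derivatives of $\Pi$ are bounded by absolute constants for $\|x\|\ge1/2$. The chain rule now gives (a) for a suitable $C$. In the multiplicative case, every $(x,A')\in\Lv$ satisfies
\[
\phi(A'x)\ge\phi(Ax_0)-\ell/8\ge\phi(x_0)-\ell/4\ge\phi(x_0)/2 .
\]
In both cases, Proposition~\ref{prop:euler} then bounds the norm in (b) below by $\ell/(4CL)$.
\end{proof}

The following examples perturb the data directly.

\begin{example}[Symmetric tensors]\label{ex:tensor}
Let $f(x,T)=\langle T,x^{\otimes p}\rangle$, where $T$ is a real symmetric tensor of order $p\ge2$, so $m=\binom{d+p-1}{p}$. The stationary points are the real eigenvectors of $T$. The gradient $\nabla_T(v^Tg)$ is the sum of the $p$ orthonormal tensors $x\otimes\dots\otimes v\otimes\dots\otimes x$, so its norm is $\sqrt p$. For $k\le3$ and $\|x\|\ge1/2$, the $k$th derivative of $\Pi(x)^{\otimes p}$ has norm $O(p^k)$. Hence every $T$ with $\|T\|\le R$ is $(1/L)$-regular for $f/L$, where $L=Cp^3(R+2)$ and $C$ is an absolute constant. Here the bounds in (a) hold around the whole sphere.
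\end{example}

\begin{example}[$L_p$-norm PCA]\label{ex:pca}
Let $f(x,A)=\|Ax\|_p^p$ with $p\ge3$, where the rows of $A\in\R^{n\times d}$ are the data vectors. Suppose that $\|A\|\le R$ and $f(x_0,A)\ge\ell$ for some $\ell\in(0,1]$. Condition (a) holds for $f/L$ with $L=C_p(R+1)^p$, where $C_p\ge1$ depends only on $p$. Take $\kappa=\ell/(2L(R+1))$. Then $f\ge\ell/2$ on $\Lv$, and Proposition~\ref{prop:euler} shows that $A$ is $\kappa$-regular for $f/L$.
\end{example}

\section{Power Iteration along a Random Walk}\label{sec:alg}

We use SCI-PI with a constant shift, as in \cite{KM,KKK}:
\begin{equation}\label{step}
x^+=\frac{\nabla f(x,\theta)+3x}{\|\nabla f(x,\theta)+3x\|}=\Pi(x+\alpha g),\qquad \alpha=\frac1{3+\lambda}.
\end{equation}
Under condition (a), the second equality is valid and $1/4\le\alpha\le1/2$.

The algorithm is motivated by a second-order calculation. Suppose that $x$ is a local maximum and that the data make a small centered random move, which changes the gradient by $b$. To first order, the value at $x$ does not change on average. Optimizing again gains about $\frac12b^T(-H)^{-1}b$. These gains are nonnegative and their expected sum is bounded, so $(-H)^{-1}$ should be moderate at most times of a random walk. We need this at the given instance. We therefore draw the number of moves at random and translate the walk so that it ends there.

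\begin{algorithm}[h]
\caption{SCI-PI along a random walk}\label{alg}
\begin{algorithmic}
\STATE \textbf{Input:} data $\theta$, starting point $x_0$, integers $N$ and $K$, move length $\eta$
\STATE Draw $J\in\{0,\dots,K-1\}$ and $\zeta_1,\dots,\zeta_K\in\{\pm m^{-1/2}\}^m$ uniformly and independently
\STATE Put $S_t=\eta(\zeta_1+\dots+\zeta_t)$ and $\theta_t=\theta-S_J+S_t$, so that $\theta_J=\theta$
\FOR{$t=1,\dots,J$}
\STATE Obtain $x_t$ from $x_{t-1}$ by $N$ steps of \eqref{step} with data $\theta_t$
\ENDFOR
\STATE \textbf{Output:} the iterates $y_0=x_J,y_1,y_2,\dots$ of \eqref{step} with data $\theta$
\end{algorithmic}
\end{algorithm}

We first record that every step is an ascent step.

\begin{proposition}\label{prop:ascent}
Let $\Lv$ belong to a $\kappa$-regular parameter, let $(x,\theta')\in\Lv$, and let $x^+$ be given by \eqref{step} with data $\theta'$. Then
\[
F(x^+,\theta')-F(x,\theta')\ \ge\ \max\big\{\|g\|^2/5,\ \|x^+-x\|^2\big\}.
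\]
In particular, $(x^+,\theta')\in\Lv$.
\end{proposition}

\begin{proof}
The segment from $x$ to $x+\alpha g$ lies in $U$, and $F(x^+,\theta')=F(x+\alpha g,\theta')$. By (a), the increase is at least $(\alpha-\alpha^2/2)\|g\|^2$. For $\alpha\in[1/4,1/2]$ the coefficient is at least $\max\{1/5,\alpha^2\}$. Finally, $\|x^+-x\|\le\alpha\|g\|$ by \eqref{G2}.
\end{proof}

Call $(x,\theta')$ \emph{$\gamma$-settled} if
\[
H(x,\theta')\preceq-\gamma I\quad\text{and}\quad\|g(x,\theta')\|\le\gamma^2/64 .
\]
Lemma~\ref{lem:local} shows that SCI-PI converges linearly from a settled point. Lemma~\ref{lem:gain} shows that at every other point, saddle points included, a random move produces a large gain. Together they give the main theorem.

\begin{theorem}\label{thm:main}
Let $\sigma,\kappa,\delta\in(0,1]$, let $\theta\sim N(\bar\theta,\sigma^2I_m)$ with arbitrary $\bar\theta$, and let $\Theta$ be a Borel set of $\kappa$-regular parameters. Run Algorithm~\ref{alg} with
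\[
h=\frac{\delta\min\{\sigma,\kappa\}}{32},\qquad N=\Big\lceil\frac{3000\,m}{\delta\kappa^2h^2}\Big\rceil,\qquad K=N^5,\qquad\eta=\frac h{\sqrt K}.
\]
With probability at least $\PP(\theta\in\Theta)-\delta$, the output converges to a strict local maximum $x^*$ of $f(\cdot,\theta)$ on $\Sp_d$, and
\begin{equation}\label{concl}
H(x^*,\theta)\preceq-\frac1{2N}I,\qquad \|y_k-x^*\|\le\Big(1-\frac1{16N}\Big)^k\quad\text{for all }k\ge0 .
\end{equation}
On this event, for every $\varepsilon\in(0,1)$, a point within distance $\varepsilon$ of $x^*$ is obtained after at most $N^6+\lceil16N\ln(1/\varepsilon)\rceil$ gradient evaluations.
\end{theorem}

\begin{proof}
Let $E$ be the event that $\theta\in\Theta$ but the conclusion fails. A run that meets an undefined update counts as a failure. We show that $\PP(E)\le\delta$.

\emph{Step 1: change of measure.} The whole run, including $\theta=\theta_0+S_J$, is a function of $(J,\zeta,\theta_0)$. Given $(J,\zeta)$, the law of $\theta_0$ is $N(\bar\theta-S_J,\sigma^2I)$. Let $\QQ$ be the law under which $(J,\zeta)$ is unchanged and $\theta_0\sim N(\bar\theta,\sigma^2I)$ is independent of it. The total variation distance between the two Gaussians is at most $\|S_J\|/(2\sigma)$, and $\E\|S_J\|^2\le K\eta^2=h^2$. Hence
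\begin{equation}\label{tv}
\PP(E)\le\QQ(E)+\frac h{2\sigma}\le\QQ(E)+\frac{\delta}{64}.
\end{equation}

From now on we work under $\QQ$ and condition on $\theta_0$. Continue the loop up to time $K$. The process $(x_t,\theta_t)_{t\le K}$ is then independent of $J$, and $\zeta_{t+1}$ is independent of the process up to time $t$. If no point of $\Theta$ is within distance $\kappa/4$ of $\theta_0$, then $E$ forces $\|S_J\|>\kappa/4$. This has probability at most $16h^2/\kappa^2\le\delta/64$. Otherwise, fix $\theta^\circ\in\Theta$ with $\|\theta^\circ-\theta_0\|\le\kappa/4$, and let $\Lv$ be its set from Definition~\ref{def:reg}.

\emph{Step 2: the total gain is bounded.} Put
\[
M_t=\eta\sum_{s<t}\nabla_\theta F(x_s,\theta_s)^T\zeta_{s+1},\qquad G_t=F(x_{t+1},\theta_{t+1})-F(x_t,\theta_{t+1}).
\]
Let $\tau$ be the first $t<K$ with $\|S_t\|>\kappa/4$ or $M_t<-\kappa/4$, and let $\tau=K$ if there is none. We claim that for $t<\tau$, the pairs $(x_t,\theta_t)$, $(x_t,\theta_{t+1})$ and $(x_{t+1},\theta_{t+1})$ lie in $\Lv$ for every value of $\zeta_{t+1}$, that $G_t\ge0$, and that
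\begin{equation}\label{onestep}
F(x_{t+1},\theta_{t+1})\ge F(x_t,\theta_t)+(M_{t+1}-M_t)-\eta^2/2+G_t .
\end{equation}
Suppose that this holds at all earlier times. Summing \eqref{onestep} gives
\[
F(x_t,\theta_t)\ge F(x_0,\theta_0)+M_t-h^2/2\ge F(x_0,\theta^\circ)-3\kappa/4 .
\]
Also $\|\theta_t-\theta^\circ\|\le\kappa/2$ and $\eta\le\kappa/4$. So the first two pairs lie in $\Lv$. Proposition~\ref{prop:ascent} covers the third pair and gives $G_t\ge0$. Taylor's formula in $\theta$ gives \eqref{onestep}, which proves the claim.

The martingales $S_t$ and $M_{t\wedge\tau}$ have increments of norm at most $\eta$. By Doob's maximal inequality,
\begin{equation}\label{stop}
\QQ(\tau<K)\le32h^2/\kappa^2\le\delta/32 .
\end{equation}
Summing \eqref{onestep} over $t<\tau$, and using $\E M_\tau=0$ and $|F|\le1$, we get
\begin{equation}\label{budget}
\E\sum_{t<\tau}G_t\le2+h^2/2\le3 .
\end{equation}

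\emph{Step 3: most times are settled.} Let $E_t$ be the event that $t<\tau$ and $(x_t,\theta_t)$ is not $(1/N)$-settled. Our parameters satisfy $N\ge16m/\kappa^2$ and $\eta\le N^{-5/2}/32$. Thus Lemma~\ref{lem:gain} applies on $E_t$ and gives
\[
\E[G_t\mid\zeta_1,\dots,\zeta_t]\ge\frac3{32}\cdot\frac{N\kappa^2\eta^2}{80m}.
\]
Since $J$ is uniform and independent of the process, \eqref{budget} yields
\begin{equation}\label{most}
\QQ(E_J)=\frac1K\sum_{t<K}\QQ(E_t)\le\frac{2560\,m}{N\kappa^2h^2}\le\frac78\,\delta .
\end{equation}
If $\tau=K$ and $E_J$ does not occur, then $(x_J,\theta)\in\Lv$ is $(1/N)$-settled, and Lemma~\ref{lem:local} gives the conclusion. By \eqref{tv}, \eqref{stop} and \eqref{most}, we have $\PP(E)\le(\frac1{64}+\frac1{32}+\frac78)\delta\le\delta$. The loop uses at most $KN=N^6$ gradients, and the rest of the count follows from \eqref{concl}.
\end{proof}

Theorem~\ref{thm:main} supplies both missing parts of the local theory: a starting point in the region of linear convergence, and a polynomial bound on the rate. The limit is an exact local maximum of the instance that was received, because the auxiliary walk has been removed entirely. The bound does not depend on the number of stationary points. It is polynomial in $1/\delta$, which is the notion of smoothed polynomial time used in \cite{BV}. The gap obtained is inverse polynomial; Huang and Sellke \cite{HS} give evidence that local optima with a constant margin cannot be found efficiently in spin glasses.

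\section{Extended Settings}\label{sec:ext}

\subsection{Sums of Scale Invariant Functions}

Euler's identity does not give transversality for a sum of scale invariant functions, such as the kurtosis-based ICA objective in \cite{KKK}. Adding a random quadratic form stays within this class and works for every smooth objective.

\begin{corollary}\label{cor:sum}
Let $\phi$ and its first three derivatives be bounded by $L\ge1$ near $\Sp_d$. Let $f(x,B)=\phi(x)+x^TBx$, where $B$ has independent $N(0,\sigma^2)$ entries. With probability at least $1-\delta$, Algorithm~\ref{alg} computes a strict local maximum of $f(\cdot,B)$ to accuracy $\varepsilon$ with $\poly(d,L,1/\sigma,1/\delta)\log(2/\varepsilon)$ gradient evaluations.
\end{corollary}

\begin{proof}
We have $\nabla_B(v^Tg)=vx^T+xv^T$, which has norm $\sqrt2$. By Markov's inequality, $\|B\|\le R=d\sqrt{2/\delta}$ with probability at least $1-\delta/2$. Every such $B$ is $(1/L')$-regular for $f/L'$, where $L'=C(L+R)$ and $C$ is an absolute constant. Apply Theorem~\ref{thm:main} to $f/L'$ with $\delta/2$.
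\end{proof}

\subsection{Block and Partially Scale Invariant Problems}\label{sec:block}

Now let the feasible set be
\[
\mathcal M=\Sp_{d_1}\times\dots\times\Sp_{d_r}\times\R^{d_0},\qquad d_1,\dots,d_r\ge2,
\]
where $r=0$ or $d_0=0$ is allowed. Let $\Pi$ normalize each spherical block and leave the free block unchanged, and let $P_x$ project onto the tangent space $T_x$ of $\mathcal M$. As before, put $F=f(\Pi(\cdot),\cdot)$, $g=\nabla F$ and $H=P_x\nabla^2FP_x$. We use the update
\begin{equation}\label{blockstep}
x^+=\Pi(x+g/2).
\end{equation}
On the spherical blocks this is block SCI-PI for $F+\|x\|^2$, and on the free block it is a gradient step. Regularity is defined as in Definition~\ref{def:reg}, with $\mathcal M$ in place of $\Sp_d$ and without the condition on $\lambda$.

\begin{theorem}\label{thm:block}
Theorem~\ref{thm:main} holds on $\mathcal M$, with the same constants, when \eqref{step} is replaced by \eqref{blockstep}.
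\end{theorem}

\begin{proof}
The proofs of Proposition~\ref{prop:ascent}, Theorem~\ref{thm:main} and Lemmas~\ref{lem:local} and~\ref{lem:gain} use the update only through the form $\Pi(x+\alpha g)$ with $\alpha\in[1/4,1/2]$. They use the feasible set only through \eqref{G1}--\eqref{G3}, which the appendix proves for $\mathcal M$.
\end{proof}

For a linear perturbation $\phi(x)+\theta^Tx$ we have $\nabla_\theta(v^Tg)=v$, so (b) is automatic. The theorem therefore covers unconstrained smooth optimization whenever the objective and its first three derivatives are polynomially bounded near the starting superlevel set. For the multilinear form $\langle T,x_1\otimes\dots\otimes x_r\rangle$, the gradient $\nabla_T(v^Tg)$ also has norm $1$. This covers locally best rank-one approximation of tensors.

The next example shows why the algorithm has to choose among the local maxima.

\begin{example}\label{ex:bad}
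Let $\psi$ be smooth with $\psi(b)=\operatorname{sign}(b)$ for $|b|\ge1/2$. On $\R^{1+n}$ consider
\[
-\frac{y^3}3+y\Big(\theta_0-\sum_{j=1}^n2^{-j}\psi(b_j)\Big)+\sum_{j=1}^n\big(\theta_jb_j-(b_j^2-1)^2\big),\qquad|\theta_0|,\dots,|\theta_n|\le\tfrac14 .
\]
Each term of the last sum has a strict local maximum near $1$ and another near $-1$. The sums $\rho=\sum_j\pm2^{-j}$ run through all odd multiples of $2^{-n}$ in $(-1,1)$, so some choice of signs gives $0<\theta_0-\rho\le2^{1-n}$. Taking $y=\sqrt{\theta_0-\rho}$ yields a strict local maximum with a Hessian eigenvalue of absolute value at most $2^{(3-n)/2}$. This happens for every $\theta$ in the stated range.
\end{example}

\subsection{Blocks of Dimension One}

Since $\Sp_1=\{\pm1\}$, a block problem with blocks of dimension one is discrete. For a quadratic form with zero diagonal, the block update $x_i\leftarrow\operatorname{sign}(\nabla_if)$ is the FLIP method for Max-Cut. We treat a more general setting.

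A \emph{linear local search problem} consists of a set of solutions, a starting solution $x_0$, a feature vector $\chi(x)\in\{0,1\}^m$ for each solution, and neighborhoods $\mathcal N(x)$. None of these depends on the weights $\theta$. A solution $x$ is a local maximum if $\theta^T\chi(y)\le\theta^T\chi(x)$ for all $y\in\mathcal N(x)$. Neighbors with $\chi(y)=\chi(x)$ are irrelevant, and we remove them. A \emph{neighborhood search} returns a best neighbor of a given solution for given real weights. In this setting we can bound the expected running time.

\begin{theorem}\label{thm:discrete}
There is a randomized algorithm that always returns a local maximum of a linear local search problem and has the following property. If $\theta\sim N(\bar\theta,\sigma^2I_m)$ with $\|\bar\theta\|_\infty\le1$ and $\sigma\le1$, then the expected number of neighborhood searches and arithmetic operations is $\poly(m,1/\sigma)$. The algorithm is given $\theta$ and $\sigma$, but not $\bar\theta$.
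\end{theorem}

\begin{proof}
We construct rounds $i=1,\dots,m$ such that round $i$ costs at most $2^i\poly(m,1/\sigma)$ and fails to find a local maximum with probability at most $19\cdot2^{-i}$. One neighborhood search tests for success, and we stop at the first success. If all rounds fail, we run ordinary local search. This takes at most $2^m$ steps, because no feature vector can repeat. Round $i+1$ is needed only if round $i$ fails, so the expected total cost is polynomial.

\emph{Step 1: one round.} Put
\[
h=\frac\sigma{18m},\qquad K=\big(2^i\lceil21m/h\rceil\big)^2,\qquad\eta=\frac h{\sqrt K}.
\]
Define $J$, $S_t$ and $\theta_t$ as in Algorithm~\ref{alg}, now with independent $\zeta_t\sim N(0,I_m)$ for $t\le2K$. At time $t\ge1$, if a best neighbor of $x_{t-1}$ under $\theta_t$ improves the objective by at least $\eta$, let $x_t$ be this neighbor. We call this a \emph{move}. Otherwise let $x_t=x_{t-1}$. The round aims to output $x_J$. Define the slack
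\[
\Delta_t=\eta-\max_{y\in\mathcal N(x_t)}\theta_t^T\big(\chi(y)-\chi(x_t)\big),
\]
with $\Delta_t=\infty$ if there is no neighbor, and let
\[
B_s=\#\{0\le t<K:\Delta_t\le\eta\sqrt s\}.
\]
If $\Delta_J>\eta$, then $x_J$ is a local maximum for $\theta_J=\theta$.

\emph{Step 2: change of measure.} Define $\QQ$ as in the proof of Theorem~\ref{thm:main}, and write $\theta=\bar\theta+\sigma z$. Then
\[
\frac{d\PP}{d\QQ}=\exp\frac{\|\sigma z-S_J\|^2-\|\sigma z\|^2}{2\sigma^2}\le\exp\Big(\frac{\|z\|\,\|S_J\|}\sigma+\frac{\|S_J\|^2}{2\sigma^2}\Big).
\]
This is at most $e$ when $\|z\|\le3\sqrt m$ and $\|S_J\|\le3h\sqrt m$. By \eqref{gauss}, every event $E$ therefore satisfies
\begin{equation}\label{lr}
\PP(E)\le e\,\QQ(E)+2e^{-2m}.
\end{equation}
Under $\QQ$ the process is independent of $J$. Lemma~\ref{lem:occ} gives
\begin{equation}\label{dfail}
\QQ(\Delta_J\le\eta)=\frac{\E_\QQ B_1}K\le\frac{21m}{h\sqrt K}\le2^{-i}.
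\end{equation}

\emph{Step 3: skipping idle times.} Simulating every time would cost order $4^i$. Put $\Lambda=\lceil3m+2\sqrt{m\ln K}\rceil$. By \eqref{gauss}, a union bound and Lemma~\ref{lem:occ}, with $\QQ$-probability at least $1-5e^{-2m}$ we have
\begin{equation}\label{good}
\|\theta_u-\theta_t\|_1\le\Lambda\eta\sqrt{u-t}\quad(0\le t<u\le K),\qquad B_s\le\frac{85sm}\eta\quad(1\le s\le K).
\end{equation}
From time $t$, the algorithm jumps to time $\min\{J,t+s_t\}$ and applies the rule of Step~1 there, where
\[
s_t=\max\Big\{1,\Big\lfloor\Big(\frac{\max\{\Delta_t,0\}}{2\Lambda\eta}\Big)^2\Big\rfloor\Big\}.
\]
It draws $J$ and $S_J$ first, and samples each further value of the walk from the Gaussian bridge between the current time and $J$. A jump costs two neighborhood searches and $\poly(m)$ other operations.

Assume \eqref{good}. At a skipped time $u$, the gain of every neighbor has changed by at most $\Delta_t/2$ since time $t$. So no move is missed, and the simulation is exact. Moreover, $\Delta_t\le2\Lambda\eta\sqrt{2s_t}$. Hence for a jump of full length,
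\[
\Delta_u\le\eta\sqrt{18\Lambda^2s_t}\qquad(t\le u<t+s_t).
\]
Consider the jumps of full length with $2^l\le s_t<2^{l+1}$, and let $s=36\Lambda^22^l$. They cover disjoint sets of at least $2^l$ times, all counted by $B_s$. If $s\le K$, there are at most $B_s/2^l\le3060\Lambda^2m/\eta$ of them. If $s>K$, there are at most $K/2^l\le36\Lambda^2$. The total number of jumps is thus at most
\[
1+3060\Lambda^2m(1+\log_2K)/\eta=2^i\,\poly(m,1/\sigma),
\]
where we used $i\le m$. We abort the round if it exceeds this number. By \eqref{lr}--\eqref{good}, the round fails with probability at most $e(2^{-i}+5e^{-2m})+2e^{-2m}\le19\cdot2^{-i}$.
\end{proof}

The results in \cite{ABPW,ER,CGVYZ} bound FLIP itself, with fixed weights and under more general noise. Theorem~\ref{thm:discrete} concerns a different algorithm. It shows that the search problem is tractable under Gaussian smoothing, but it does not bound the running time of FLIP.

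\section{Applications}\label{sec:app}

We now apply the theorems to concrete problems. In the smooth cases, Algorithm~\ref{alg} is run on the normalized objectives of Section~\ref{sec:model}.

\begin{corollary}\label{cor:si}
In each of the following cases, with probability at least $1-3\delta$, a strict local maximum is computed to accuracy $\varepsilon$ with $W\log(2/\varepsilon)$ gradient evaluations.
\begin{enumerate}
\item The objective is $\phi(Ax)$, with $\phi$ as in Proposition~\ref{prop:all}, $A\sim N(I,\sigma^2I_{d^2})$ and $\sigma\big(2\sqrt d+\sqrt{2\ln(1/\delta)}\big)\le\ell/(8L)$. Here $W=\poly(d,L/\ell,1/\sigma,1/\delta)$.
\item The objective is $\|Ax\|_p^p$ for a fixed $p\ge3$, with $A\sim N(\bar A,\sigma^2I_{nd})$ and $\|\bar A\|\le1$. Here $W=\poly(n,d,1/\sigma,1/\delta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
A standard Gaussian $d\times d$ matrix has operator norm at most $2\sqrt d+\sqrt{2\ln(1/\delta)}$ with probability at least $1-\delta$. So the first case follows from Proposition~\ref{prop:all} and Theorem~\ref{thm:main}. In the second case, each of the bounds $\|A\|\le1+\sqrt{nd/\delta}$ and $|(Ax_0)_1|\ge\sigma\delta$ fails with probability at most $\delta$. Apply Example~\ref{ex:pca} with $\ell=(\sigma\delta)^p$, and then Theorem~\ref{thm:main}.
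\end{proof}

\begin{corollary}\label{cor:tensor}
Let $T\sim N(\bar T,\sigma^2I_m)$ be a real symmetric tensor of any order $p\ge2$ and dimension $d\ge2$, with $\|\bar T\|\le1$. There is a randomized algorithm that almost surely halts with a point from which shifted SCI-PI is certified to converge to a real eigenvector of $T$. This eigenvector is a strict local maximum of $\langle T,x^{\otimes p}\rangle$. For every $\delta\in(0,1)$, with probability at least $1-\delta$ it is computed to accuracy $\varepsilon$ in $\poly(m,1/\sigma,1/\delta)\log(2/\varepsilon)$ operations.
\end{corollary}

\begin{proof}
For $i=1,2,\dots$, put $R=1+\sqrt{2^im}$. If $\|T\|\le R$, run the loop of Algorithm~\ref{alg} with failure parameter $2^{-i}$ and the constants of Example~\ref{ex:tensor}. Halt if $(x_J,T)$ is $(1/N)$-settled. This test is a linear algebra computation, and Lemma~\ref{lem:local} certifies the result. By Markov's inequality and the proof of Theorem~\ref{thm:main}, attempt $i$ fails to produce a settled point with probability at most $2^{1-i}$. Since $p,d\le m$, its cost and its value of $N$ are $\poly(m,1/\sigma,2^i)$. It remains to sum over $i\le\lceil\log_2(2/\delta)\rceil$.
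\end{proof}

For $\bar T=0$, the objective is a Kostlan random polynomial, that is, the spherical $p$-spin Hamiltonian. Corollary~\ref{cor:tensor} then finds a real solution of the square system $\nabla f(x)=\lambda x$, $\|x\|=1$. It is a high-probability counterpart, for real gradient systems, of the results on Smale's 17th problem in \cite{BP,BC,Lairez}.

\begin{corollary}\label{cor:cut}
Suppose that the weights or costs lie in $[-1,1]$ and receive independent $N(0,\sigma^2)$ perturbations. The following can be found in expected time polynomial in the size of the instance and $1/\sigma$: a locally maximal cut of an arbitrary graph, and a pure Nash equilibrium of a congestion game with explicitly listed strategies and cost tables.
\end{corollary}

\begin{proof}
For cuts, let $\chi$ indicate the cut edges, and let neighbors differ in one vertex. For games, use one feature for each resource $r$ and each $k\ge1$. It indicates that at least $k$ players use $r$, and its weight is minus the cost of $r$ at load $k$. Let neighbors differ in the strategy of one player. The objective is then minus Rosenthal's potential, whose local minima are the pure equilibria \cite{Ros}. In both cases the neighborhoods can be enumerated, so Theorem~\ref{thm:discrete} applies.
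\end{proof}

Both problems are PLS-complete in the worst case \cite{SY,FPT}.

\section{Final Remarks}

The local linear convergence of SCI-PI becomes a global polynomial bound once the instance is slightly random and the iteration is started by a random walk of the data. The argument needs only ascent, a bounded objective, and noise that reaches every direction. This is why it applies to discrete problems as well.

The results concern local maxima only. The exponents are large and have not been optimized, and in the smooth case we bound the tail of the running time but not its mean. Condition (b) can fail when only the data of a mixture model or a nonnegative factorization are perturbed, because of symmetries and active nonnegativity constraints. Treating these cases, and deciding whether the walk can be omitted for polynomial objectives, are natural next problems.

\appendix
\section{Additional Lemmas}

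Let $\mathcal M$ be as in Section~\ref{sec:block}; the sphere is a special case. For $x,y\in\mathcal M$, $u\in T_x$ and $u'\in T_y$, we have
\begin{gather}
\|(I-P_x)(y-x)\|\le\tfrac12\|y-x\|^2,\qquad\|(I-P_x)u'\|\le\|y-x\|\,\|u'\|,\label{G1}\\
\|\Pi(x+u)-x\|\le\|u\|,\qquad\|\Pi(x+u)-x-u\|\le\tfrac12\|u\|^2,\label{G2}\\
\|(I-P_x)\nabla^2F(x)u\|\le\|g(x)\|\,\|u\|,\qquad\|g(\Pi(x+u))\|\le\big(1+\tfrac12\|u\|^2\big)\|\nabla F(x+u)\|.\label{G3}
\end{gather}
It suffices to check these block by block, and they are trivial on the free block. On a sphere, \eqref{G1} follows from $x^T(y-x)=-\frac12\|y-x\|^2$ and $x^Tu'=(x-y)^Tu'$. For \eqref{G2}, note that $1\le\|x+u\|\le1+\frac12\|u\|^2$ and that $\Pi(x+u)$ is the projection of $x+u$ onto the unit ball. For \eqref{G3}, $F$ is invariant under rescaling a block $b$. This gives $x_b^T\nabla_bF(x)=0$, whose derivative along $u$ is $x_b^T(\nabla^2F(x)u)_b=-u_b^Tg_b$. It also gives $\nabla_bF(\Pi(z))=\|z_b\|\nabla_bF(z)$.

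We also use the standard bound
\begin{equation}\label{gauss}
\Pr(\|z\|>\sqrt m+t)\le e^{-t^2/2}\qquad\text{for }z\sim N(0,I_m),\ t\ge0 .
\end{equation}

\subsection{For the Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:block}}

The first lemma is a quantitative form of the local convergence theorem of \cite{KKK}. It does not assume that a local maximum is known to be nearby.

\begin{lemma}\label{lem:local}
Fix the data. Suppose that $y_0$ is $\gamma$-settled with $0<\gamma\le1$, and that the bounds in (a) hold within distance $1/2$ of $y_0$. Then the iterates $y_k$ converge to a strict local maximum $x^*$ with $H(x^*)\preceq-\frac\gamma2I$, and $\|y_k-x^*\|\le\frac\gamma8(1-\frac\gamma{16})^k$.
\end{lemma}

\begin{proof}
Let $y\in\mathcal M$ with $r=\|y-y_0\|\le\gamma/8$, and let $u\in T_y$ be a unit vector. By \eqref{G1}, the vector $w=P_{y_0}u$ satisfies $\|u-w\|\le r$ and $\|w\|^2\ge1-r^2$. Hence
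\[
u^T\nabla^2F(y)u\le w^T\nabla^2F(y_0)w+3r\le-\gamma(1-r^2)+3r\le-\gamma/2 .
\]
So the eigenvalues of $H(y)$ lie in $[-1,-\gamma/2]$, and $\|I+\alpha H(y)\|\le1-\gamma/8$ on $T_y$. Write $g=g(y)$. Taylor's formula and the first part of \eqref{G3} give
\[
\|\nabla F(y+\alpha g)\|\le\|(I+\alpha H(y))g\|+\alpha\|g\|^2+\tfrac12\alpha^2\|g\|^2\le\big(1-\tfrac\gamma8+\tfrac58\|g\|\big)\|g\| .
\]
By the second part of \eqref{G3} and $\|g\|\le1$, we get $\|g(y^+)\|\le(1-\gamma/8+\|g\|)\|g\|$.

It follows by induction that
\[
\|g(y_k)\|\le\frac{\gamma^2}{64}\Big(1-\frac\gamma{16}\Big)^k,\qquad\|y_{k+1}-y_0\|\le\frac12\sum_{j\le k}\|g(y_j)\|\le\frac\gamma8 .
\]
So the iterates converge, and summing the same series from $k$ onward gives the stated rate. The limit has $g(x^*)=0$ and $H(x^*)\preceq-\frac\gamma2I$.
\end{proof}

\begin{lemma}\label{lem:gain}
Let $\Lv$ belong to a $\kappa$-regular parameter, let $N\ge16m/\kappa^2$, and let $0<\eta\le N^{-5/2}/32$. Let $\zeta$ be uniform on $\{\pm m^{-1/2}\}^m$ and put $\theta''=\theta'+\eta\zeta$. Suppose that $(x,\theta')\in\Lv$ is not $(1/N)$-settled, and that $(x,\theta'')\in\Lv$ for every $\zeta$. Let $z_0=x,z_1,\dots,z_N$ be the iterates with data $\theta''$. Then, with probability at least $3/32$,
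\[
G:=F(z_N,\theta'')-F(x,\theta'')\ \ge\ \frac{N\kappa^2\eta^2}{80m}.
\]
\end{lemma}

\begin{proof}
Put $a=\kappa\eta/(4\sqrt m)$, so that the target is $Na^2/5$. The hypotheses imply
\begin{equation}\label{small}
\eta\le\frac1{128N^2},\qquad Na^2\le\Big(\frac1{128N^2}\Big)^2,\qquad N^2a\le1,\qquad\eta^2\le\frac a2 .
\end{equation}
If $\|g(x,\theta')\|>1/(64N^2)$, then $\|g(x,\theta'')\|\ge1/(128N^2)$ for every $\zeta$. By Proposition~\ref{prop:ascent}, the first step already gains $Na^2/5$.

Otherwise $H(x,\theta')$ has a unit eigenvector $v\in T_x$ with eigenvalue $\nu>-1/N$. Choose its sign so that $v^Tg(x,\theta')\ge0$. By (b), the vector $w=\nabla_\theta(v^Tg(x,\theta'))$ has $\|w\|\ge\kappa$. The variable $Z=(w^T\zeta)^2$ has $\E Z=\|w\|^2/m$ and $\E Z^2\le3(\E Z)^2$. The Paley--Zygmund inequality gives $\Pr(Z\ge\E Z/4)\ge3/16$. By symmetry, with probability at least $3/32$,
\begin{equation}\label{kick}
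\eta\,w^T\zeta\ge\frac{\eta\kappa}{2\sqrt m}=2a .
\end{equation}

Assume \eqref{kick}, and suppose for a contradiction that $G<Na^2/5$. Write $g_k=g(z_k,\theta'')$. Proposition~\ref{prop:ascent} and the Cauchy--Schwarz inequality give, for $k<N$,
\[
\|g_k\|^2\le5G\le a,\qquad\|z_k-x\|\le\sqrt{NG}\le r:=Na/2 .
\]
We show by induction that $v^T(z_k-x)\ge0$ and $v^Tg_k\ge a$ for all $k<N$. The first inequality holds for $k=0$. If it holds for $k$, then \eqref{G1} gives
\[
v^T\nabla^2F(x,\theta')(z_k-x)\ge\nu\,v^T(z_k-x)-\frac{r^2}2\ge-\frac rN-\frac{r^2}2 .
\]
Expanding $v^T\nabla F$ around $(x,\theta')$, and using \eqref{small} and \eqref{kick}, we obtain
\[
v^Tg_k\ge2a-\frac rN-\frac{r^2}2-\frac{r^2+\eta^2}2\ge2a-\frac a2-\frac a4-\frac a4=a .
\]
By \eqref{G2}, $v^T(z_{k+1}-z_k)\ge\alpha\,v^Tg_k-\frac12\alpha^2\|g_k\|^2>0$, which completes the induction. Thus all $N$ steps have $\|g_k\|\ge a$. Proposition~\ref{prop:ascent} now gives $G\ge Na^2/5$, a contradiction.
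\end{proof}

\subsection{For the Proof of Theorem~\ref{thm:discrete}}

\begin{lemma}\label{lem:occ}
Consider the process in Step~1 of the proof of Theorem~\ref{thm:discrete} under $\QQ$. Then $\E B_1\le21m/\eta$. Moreover, with probability at least $1-4e^{-2m}$, we have $B_s\le85sm/\eta$ for all integers $1\le s\le K$.
\end{lemma}

\begin{proof}
Let $V$ be the number of moves up to time $2K$, and let $M=\eta\sum_{t=1}^{2K}\zeta_t^T\chi(x_{t-1})$. Every move gains at least $\eta$. Telescoping $\theta_t^T\chi(x_t)$ therefore gives
\[
\eta V\le\theta_{2K}^T\chi(x_{2K})-\theta_0^T\chi(x_0)-M\le\|\theta_0\|_1+\|S_{2K}\|_1-M .
\]
The three terms have means at most $2m$, $m$ and $0$, so $\E V\le3m/\eta$. By \eqref{gauss}, each of the bounds $\|\theta_0\|_1\le4m$ and $\|S_{2K}\|_1\le m$ fails with probability at most $e^{-2m}$. The increments of $M$ are conditionally centered Gaussians of variance at most $\eta^2m$, so $\QQ(M<-m)\le e^{-m/(4h^2)}\le e^{-2m}$. Hence $V\le6m/\eta$ with probability at least $1-3e^{-2m}$.

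Suppose that $t<K$, $s\le K$ and $\Delta_t\le\eta\sqrt s$, and let $y$ be a best neighbor of $x_t$ under $\theta_t$. Given the past, $\theta_{t+s}^T(\chi(y)-\chi(x_t))$ is Gaussian with mean $\eta-\Delta_t$ and variance at least $\eta^2s$. It is at least $\eta$ with probability at least $\Pr(N(0,1)\ge1)>1/7$. In that case a move must occur at some time in $(t,t+s]$. For $s=1$, this gives $\E B_1\le7\,\E V\le21m/\eta$.

For general $s$, fix a residue class modulo $s$. Regard each time $t$ in this class that is counted by $B_s$ as a trial, which succeeds if there is a move in $(t,t+s]$. These intervals are disjoint. So there are at most $V$ successes, and each trial succeeds with probability at least $1/7$ given the earlier outcomes. Let $n_0=\lceil84m/\eta\rceil$. If there are at least $n_0$ trials and $V\le6m/\eta$, then at most $n_0/14$ of the first $n_0$ trials succeed. By comparison with a binomial variable and the Chernoff bound, this has probability at most $e^{-n_0/56}\le e^{-m/\eta}$.

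There are at most $K^2\le\eta^{-4}$ choices of $s$ and a class, and $\eta^{-4}e^{-m/\eta}\le e^{-2m}$ because $\eta\le1/18$. Outside the exceptional events, each of the $s$ classes has fewer than $n_0\le85m/\eta$ trials.
\end{proof}

\end{document}
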